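\documentclass[10pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\VV}{{\mathcal V}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[The last invariant circle of a smooth twist map]
{The last invariant circle of a smooth twist map: on a question of Katok
and Krikorian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Katok and Krikorian have asked whether a smooth area preserving twist map
can have an isolated invariant circle with irrational rotation number.  We
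prove that in a generic one-parameter family of $C^\infty$ twist maps, the
last invariant circle to break up is unique and has irrational rotation
number.  It follows that there are $C^\infty$ twist maps whose only invariant
circle is irrational, and that maps with an isolated irrational circle are
dense near the integrable one.
\end{abstract}

\maketitle

\section{Introduction}

An invariant circle of an area preserving twist map of the cylinder (always
assumed to be homotopically non-trivial) is {\it isolated} if it has a
neighborhood which meets no other invariant circle.  It is then the common
boundary of two regions of instability.  In \cite{KK}, Katok and Krikorian
observe that their construction gives smooth examples with rational rotation
number, and they leave open the following question: {\it can a smooth twist
map have an isolated invariant circle with irrational rotation number?}

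Smooth irrational circles with Diophantine rotation number are never
isolated, by KAM theory.  Irrational circles bounding a region of instability
on one side are abundant, since a generic map has no rational invariant circle
\cite{R}, \cite{H2}.  In low regularity ($C^1$ and $C^2$), Arnaud \cite{Ar} has
constructed irrational boundaries with prescribed features.  For $C^\infty$
maps, non-differentiable circles with Denjoy dynamics were obtained recently
in \cite{J}.

Numerical work suggests where isolated circles should be found.  Since
Greene \cite{G}, one expects that when a parameter is increased until all
invariant circles have been destroyed, there is a single ``last'' one, and that
the same happens locally in the rotation number (see MacKay and Stark
\cite{MS}).  We prove here that this is true for generic $C^\infty$ families,
which in particular answers the question above.

The proof requires no description of circles at the moment of breakup.  The
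last parameter at which there is a circle in a given range of rotation numbers
is an upper semicontinuous function of the family, so it is continuous at
generic families.  Circles with different rotation numbers are disjoint, so a
tie between two ranges can be broken by shifting the parameter near one of
them only.  The statement is in the spirit of Ma\~n\'e's theorem on the generic
uniqueness of minimizing measures \cite{Mn}, though no convexity is available
here.  We use cutoff functions, and we obtain nothing for real analytic maps.
Nor do we address the conjecture that the last circle has noble rotation
number.

The consequences for individual maps are drawn in \S\ref{single}.

\section{Main result}

\subsection{Generic families}

Let $\EE$ be the Fr\'echet space of $C^\infty$ functions $e:\R^2 \to \R$ which
satisfy $e(x+1,x'+1)=e(x,x')$ and are bounded together with each of their
derivatives.  Let $\HH$ be the set of functions
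$$
h(x,x')=\tfrac12 (x'-x)^2+e(x,x'), \qquad e \in \EE, \qquad
\sup \partial_1 \partial_2 h<0 .
$$
Each $h \in \HH$ generates a diffeomorphism $F_h:(x,y) \mapsto (x',y')$ of
$\R^2$ through $y=-\partial_1 h(x,x')$ and $y'=\partial_2 h(x,x')$.  It is the
lift of an exact area preserving $C^\infty$ twist map of $\R/\Z \times \R$.  By
a {\it circle of $h$} we mean a homotopically non-trivial invariant Jordan
curve of this map.  Rotation numbers are computed with the lift $F_h$.

Let $\FF$ be the set of families $H=(h_t)_{t \in \R}$ of the form
$h_t(x,x')=\frac12 (x'-x)^2+e_t(x,x')$, where $e_t \in \EE$, the function
$(t,x,x') \mapsto e_t(x,x')$ is $C^\infty$ and bounded on $\R^3$ together with
each of its derivatives, and $\sup_{\R^3} \partial_1 \partial_2 h_t<0$.  It is
an open subset of a translate of a Fr\'echet space, hence a Baire space.  For
$H \in \FF$, let
$$
S(H)=\{(t,\alpha) \in \R^2 : h_t \text{ has a circle with rotation number }
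\alpha\}.
$$
We call $(t,\alpha) \in S(H)$ a {\it breakup point} if $(u,\alpha) \notin S(H)$
for some $u>t$ arbitrarily close to $t$.  We call it {\it terminal} if for some
$\epsilon>0$ the set $S(H)$ does not meet
$(t,t+\epsilon] \times [\alpha-\epsilon,\alpha+\epsilon]$.  In this case the
circles of $h_t$ with rotation number $\alpha$ are also called terminal.  For
example, if $t$ is the last parameter at which there are any circles, then all
circles of $h_t$ are terminal.

\begin{thm} \label{main}
For every $H$ in a residual subset of $\FF$:
\begin{enumerate}
\item[(a)] All circles of all the $h_t$ have irrational rotation number.
\item[(b)] Each $h_t$ has at most one terminal circle, and a terminal circle is
isolated.
\item[(c)] The closure of the set of terminal points contains every breakup
point, and every $(t,\alpha)$ such that $h_t$ has a $C^\infty$ circle with
rotation number $\alpha$.
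\end{enumerate}
\end{thm}

We first collect four classical facts about circles (see \cite{H2},
\cite{Ma}), recalling the arguments when they are short.

(P1)\, {\it Locality.}  By Birkhoff's Theorem \cite{B}, \cite{H2}, a circle of
$h$ is the graph of a Lipschitz function $\psi$.  The first coordinate $g(x)$
of $F_h(x,\psi(x))$ defines an increasing homeomorphism of $\R$ with
$g(x+1)=g(x)+1$ and
\begin{equation} \label{EL}
\partial_2 h(g^{-1}(x),x)+\partial_1 h(x,g(x))=0, \qquad x \in \R.
\end{equation}
Conversely, any such homeomorphism yields the circle
$\psi(x)=-\partial_1 h(x,g(x))$.  We will identify the circle with $g$, and
write $\rho(g)$ for its rotation number.  By (\ref{EL}), if $g$ is a circle of
$h$, and $\tilde h \in \HH$ coincides with $h$ near the graph of $g$, then $g$
is a circle of $\tilde h$.

(P2)\, {\it Compactness.}  Suppose that $\partial_1 \partial_2 h \leq -m<0$.
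Subtracting the equations (\ref{EL}) at two points $x<z$ gives
$$
m \big( g(z)-g(x)+g^{-1}(z)-g^{-1}(x) \big) \leq
\int_x^z \big( \partial_2^2 h(g^{-1}(x),w)+\partial_1^2 h(w,g(x)) \big) dw .
$$
In particular we have Mather's inequality
\begin{equation} \label{mather}
\partial_2^2 h(g^{-1}(x),x)+\partial_1^2 h(x,g(x)) \geq 0, \qquad x \in \R,
\end{equation}
and $g^{\pm 1}$ are Lipschitz, locally uniformly in $h$.  Moreover
$|g(x)-x-\rho(g)|<1$.  So if $h_n \to h$ and the $g_n$ are circles of $h_n$ with
bounded rotation numbers, then a subsequence converges uniformly to a circle of
$h$, and the rotation numbers converge as well.  We will often use this in the
following form.  Let $K \subset \R$ be compact, and let $U \subset \R^2$ be an
open set (possibly empty) which is invariant under translation by $(1,1)$.  If
$U$ contains the graphs of all circles $g$ of $h$ with $\rho(g) \in K$, then
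the same is true for every $\tilde h$ close to $h$.

(P3)\, {\it Disjointness.}  If $g_1$, $g_2$ are circles of $h$ and
$g_1(x)=g_2(x)$ for some $x$, then the circles share an orbit, so
$\rho(g_1)=\rho(g_2)$.  Furthermore, there is at most one circle with a given
irrational rotation number.  Indeed, two such circles must meet, because the
rotation number is strictly monotone at irrational values.  The disks enclosed
between them are permuted, and none of them is periodic since $g_1$ has no
periodic points modulo $1$.  As their total area is finite, there are no such
disks.

(P4)\, {\it Persistence.}  If $h$ has a $C^\infty$ circle whose rotation number
$\omega$ is irrational of bounded type, then every $\tilde h$ close to $h$ has
a circle with rotation number $\omega$.  This is the KAM Theorem \cite{Mo},
\cite{SZ}, which applies because $g$ is $C^\infty$ conjugate to a rotation by
Herman's Theorem \cite{H1}.

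\medskip

The main step is to show that ties are exceptional.  By a {\it window} we mean
a finite union of non-degenerate compact intervals with rational endpoints.
Fix $a<b$.  For a compact set $K \subset \R$, let
$$
\tau_K(H)=\max \{t \in [a,b] : (t,\alpha) \in S(H) \text{ for some }
\alpha \in K\},
$$
with $\tau_K(H)=a-1$ if there is no such $t$.  By (P2), the maximum is attained
and $\tau_K:\FF \to \R$ is upper semicontinuous.  Given a window $J$ and an
integer $n \geq 1$, let
$Z(H)=\{\alpha \in J : (\tau_J(H),\alpha) \in S(H)\}$ and
$$
\NN(a,b,J,n)=\big\{H \in \FF : a+\tfrac1n \leq \tau_J(H) \leq b-\tfrac1n,\
\diam Z(H) \geq \tfrac3n \big\}.
$$

\begin{lemma} \label{ties}
The set $\NN=\NN(a,b,J,n)$ is nowhere dense in $\FF$.
\end{lemma}

\begin{proof}
A semicontinuous function on a Baire space is continuous at each point of a
residual set.  Hence the families $H$ at which $\tau_K$ is continuous for every
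window $K$ are dense.  It is enough to show that every neighborhood of such an
$H$ contains a non-empty open set disjoint from $\NN$.  Let $\tau=\tau_J(H)$.
By continuity of $\tau_J$, we may assume that
$a+\frac1n \leq \tau \leq b-\frac1n$.

Subdividing $J$, we find an interval $K \subset J$ with rational endpoints and
length less than $\frac1n$ such that $\tau_K(H)=\tau$.  Let
$$
K'=\{\alpha \in J : \dist(\alpha,K) \geq \tfrac1n\}.
$$
Let $C$ and $C'$ be the unions of the graphs of the circles $g$ of $h_\tau$ with
$\rho(g) \in K$ and $\rho(g) \in K'$, respectively.  These sets are compact
modulo translation by $(1,1)$, by (P2), and disjoint, by (P3).  So there are
translation invariant open sets $U \supset C$, $U' \supset C'$ and a function
$\chi \in \EE$ with $\chi=1$ on $U$ and $\chi=0$ on $U'$.

By (P2), there are $0<\eta<\frac1n$ and an open neighborhood $\VV$ of $H$ with
the following property: if $\tilde H \in \VV$ and $|t-\tau| \leq \eta$, then the
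graph of a circle $g$ of $\tilde h_t$ lies in $U$ when $\rho(g) \in K$, and in
$U'$ when $\rho(g) \in K'$.  Shrinking $\VV$, we may also assume that
$\tau_J<\tau+\frac\eta2$ on $\VV$.  Define $H^\delta$ by
$$
h^\delta_t=\chi h_t+(1-\chi) h_{t+\delta}.
$$
Then $H^\delta \to H$ as $\delta \to 0$.  Fix $0<\delta<\frac\eta2$ so small
that $H^\delta \in \VV$.

We claim that $\tau_{K'}(H^\delta) \leq \tau-\delta$.  Otherwise $h^\delta_t$
has a circle $g$ with $\rho(g) \in K'$ for some
$\tau-\delta<t<\tau+\frac\eta2$.  Its graph lies in $U'$, where
$h^\delta_t=h_{t+\delta}$, so $g$ is a circle of $h_{t+\delta}$ by (P1).  Since
$\tau<t+\delta<b$, this contradicts the definition of $\tau$.  By upper
semicontinuity, we conclude that
\begin{equation} \label{loser}
\tau_{K'}(H^\delta+E)<\tau-\tfrac\delta2
\end{equation}
for every sufficiently small perturbation $E=(e_t)$.

On the other hand, $\tau_K$ is continuous at $H$.  So for small $E$ we have
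$H+E \in \VV$, and $t=\tau_K(H+E)$ satisfies $|t-\tau|<\frac\delta2$.  Thus
$h_t+e_t$ has a circle $g$ with $\rho(g) \in K$.  Its graph lies in $U$, where
$h_t+e_t=h^\delta_t+e_t$, and (P1) gives
\begin{equation} \label{winner}
\tau_K(H^\delta+E)>\tau-\tfrac\delta2 .
\end{equation}

By (\ref{loser}) and (\ref{winner}), $Z(H^\delta+E)$ is disjoint from $K'$, so
its diameter is less than $\frac3n$.  Hence a neighborhood of $H^\delta$ is
disjoint from $\NN$.  As $\delta$ is arbitrarily small, the result follows.
\end{proof}

The next lemma is a version with a parameter of the classical fact that
rational circles are not generic \cite{R}, \cite{H2}.

\begin{lemma} \label{rational}
For every $H \in \FF$ there are $1$-periodic functions $V$, arbitrarily small
in the $C^\infty$ topology, such that for no $t \in \R$ does
$h_t(x,x')+V(x)$ have a circle with rational rotation number.
\end{lemma}

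\begin{proof}
For each interval $I$ with rational endpoints and length less than $1$, and each
$j \in \{1,2,3\}$, choose a $1$-periodic $C^\infty$ function supported in $I+\Z$
which is a non-zero multiple of $x^j$ on the middle third of $I$.  Enumerate
these functions as $\phi_k$, $k \in \N$, and scale them so that
$\|\phi_k\|_{C^k} \leq 2^{-k}$.  We give $[-1,1]^\N$ the product topology and
the product of the uniform probability measures, and we let
$V_s=\sum s_k \phi_k$ for $s \in [-1,1]^\N$.  The map $s \mapsto V_s$ is
continuous into $C^\infty$, and open sets have positive measure.  So it is
enough to fix $p/q$ in lowest terms and to show that, for almost every $s$, no
$h_t+V_s$ has a circle with rotation number $p/q$.  The exceptional sets to
which we apply Fubini's Theorem below are projections of $\sigma$-compact sets,
so they are measurable.

\smallskip
\noindent {\it Step 1: for almost every $s$, all periodic points on such circles
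are hyperbolic.}
Let $g$ be a circle of $h=h_t+V_s$ with $\rho(g)=p/q$, let $\psi$ be as in
(P1), and let $\Psi$ be a primitive of $\psi$.  The $C^1$ function
$h(x,x')+\Psi(x)-\Psi(x')$ has zero gradient on the graph of $g$, so it is
constant there.  Its derivative in $x$ is
$\partial_1 h(x,x')-\partial_1 h(x,g(x))$, which has the sign of $g(x)-x'$, so
this constant is its minimum.  Consequently, if $g^q(x_0)=x_0+p$ and
$x_i=g^i(x_0)$, then $X=(x_0,\dots,x_{q-1})$ is a minimum of the periodic action
$$
W(w_0,\dots,w_{q-1})=\sum_{i=0}^{q-1} h(w_i,w_{i+1}), \qquad w_q=w_0+p .
$$
A non-degenerate minimum of $W$ corresponds to a hyperbolic periodic orbit
\cite{MM}.

Suppose that the minimum is degenerate.  The matrix $D^2W(X)$ is positive
semidefinite.  Its off-diagonal entries are negative for cyclically adjacent
indices and zero otherwise.  Replacing the entries of a vector in its kernel by
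their absolute values therefore gives a vector in the kernel, and if one entry
of the latter vanishes then so do the adjacent ones.  So the kernel contains a
vector $\xi$ with all $\xi_i>0$ and $\sum \xi_i=1$.  Since $X$ is a minimum,
\begin{equation} \label{degenerate}
DW(X)=0, \qquad D^2W(X)\xi=0, \qquad D^3W(X)(\xi,\xi,\xi)=0 .
\end{equation}
These are $2q+1$ equations in the $2q$ variables $(t,X,\xi)$.  The contributions
of $V_s$ to them are $V_s'(x_i)$, $V_s''(x_i)\xi_i$ and
$\sum V_s'''(x_i)\xi_i^3$.

The $x_i$ are distinct modulo $1$, so they lie in the open middle thirds of
intervals $I_0,\dots,I_{q-1}$ as above which are disjoint modulo $1$.  There are
countably many choices of such intervals.  Fix one, and fix all coordinates of
$s$ except for the $3q$ attached to these intervals.  The left hand side of
(\ref{degenerate}) is a surjective affine function of the $3q$ free coordinates.
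So the solutions form a manifold of dimension $3q-1$, whose projection to these
coordinates has measure zero.  Step 1 follows by Fubini's Theorem.

\smallskip
\noindent {\it Step 2: for almost every $s$, there is no such circle all of
whose periodic points are hyperbolic.}
A circle $g$ of this kind has finitely many periodic points modulo $1$, and its
other orbits are asymptotic to periodic ones in both directions.  We can thus
choose non-periodic rational numbers $x_0$, $z_0$ whose orbits $x_n=g^n(x_0)$ and
$z_n=g^n(z_0)$ are distinct modulo $1$.  Each of $x_0$, $z_0$ is then at positive
distance, modulo $1$, from all other points of the two orbits.

Fix the rational numbers $x_0$, $z_0$, and let $\Omega$ be the set of all
$(t,s,(x_n),(z_n))$ which arise in this way, the sequences being given the
uniform distance.  The sequences $x_n-np/q$ and $z_n-np/q$ are asymptotic to
$q$-periodic ones as $n \to \pm\infty$, so $\Omega$ is a separable metrizable
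space.  Hence it suffices to show that each point of $\Omega$ has a neighborhood
whose projection to $[-1,1]^\N$ has measure zero.

Fix $(t,s,(x_n),(z_n)) \in \Omega$.  Choose $k$ such that $\phi_k'(x_0) \neq 0$
and the support of $\phi_k$ is at positive distance from all $x_n$, $n \neq 0$,
and from all $z_n$.  Choose $l$ in the same way for $z_0$.  Let $\delta>0$ be
small, and in particular less than these distances.  Near $(x_0,\psi(x_0))$ the
circle is an arc of the stable manifold of a hyperbolic periodic orbit, and also
an arc of an unstable manifold.  This arc is transverse to the vertical, since
$\psi$ is Lipschitz.  By the Stable Manifold Theorem with parameters, for
$(t',s')$ in a small product neighborhood of $(t,s)$ there is exactly one
$y^+=y^+(t',s')$ such that the first coordinate of
$F_{h_{t'}+V_{s'}}^n(x_0,y^+)$ is within $\delta$ of $x_n$ for all $n \geq 0$, and
exactly one $y^-$ with the same property for all $n \leq 0$.  Both are
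continuous in $(t',s')$ and smooth in $t'$.  Let $D_1=y^--y^+$, and define $D_2$
likewise from $(z_n)$.  All points of $\Omega$ near the given one satisfy
$D_1=D_2=0$.

Now $F_{h+c\phi}(x,y)=F_h(x,y+c\phi'(x))$ for any periodic function $\phi(x)$.
By the choice of $k$ and $\delta$, increasing $s'_k$ by $c$ therefore decreases
$y^+$ by $c\phi_k'(x_0)$, and changes neither $y^-$ nor $D_2$.  The same applies
to $l$, with the two orbits exchanged.  So when the other coordinates of $s'$
are fixed,
$$
(D_1,D_2)=A(t')+\big( \phi_k'(x_0)s'_k,\ \phi_l'(z_0)s'_l \big)
$$
for some smooth function $A$.  The pairs $(s'_k,s'_l)$ for which this vanishes
at some $t'$ lie in the image of a smooth curve, which has zero area.  We
conclude again by Fubini's Theorem.
\end{proof}

It remains to produce terminal points.  Given an open set $Q \subset \R^2$, let
us say that $H$ {\it loses a window in $Q$} if there is a rectangle
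$[t_0,t_1] \times J \subset Q$, where $t_0<t_1$ and $J$ is a compact interval
with rational endpoints, such that $S(H)$ meets $\{t_0\} \times J$ but not
$\{t_1\} \times J$.  Let $\OO_Q$ be the interior of the set of such families.

\begin{lemma} \label{loses}
Let $H \in \FF$ and $(t_0,\alpha) \in Q$.  If $\alpha$ is irrational and
$h_{t_0}$ has a $C^\infty$ circle $g$ with rotation number $\alpha$, then $H$
belongs to the closure of $\OO_Q$.
\end{lemma}

\begin{proof}
We use Herman's observation that the dynamics on a circle can be prescribed
\cite{H2}.  The map $g$ is a $C^\infty$ diffeomorphism.  Let $g_c=g+c$, and
define $P_c$ by $P_c(0)=0$ and
$$
P_c'(x)=-\partial_2 h_{t_0}(g_c^{-1}(x),x)-\partial_1 h_{t_0}(x,g_c(x)).
$$
After a change of variables in the first term, we see that
$\int_0^1 P_c'=-\int_0^1 \frac{d}{dx} h_{t_0}(x,g_c(x))\,dx=0$, so $P_c$ is
periodic.  By (\ref{EL}), $g_c$ is a circle of $h_{t_0}(x,x')+P_c(x)$, and
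$P_c \to 0$ in the $C^\infty$ topology as $c \to 0$.

Fix $t_1>t_0$ with $[t_0,t_1] \times \{\alpha\} \subset Q$, and a compactly
supported $C^\infty$ function $\kappa$ with $\kappa(t_0)=1$ and $\kappa(t_1)=0$.
Let $\epsilon>0$ be small.  Since $\alpha$ is irrational, the numbers
$\rho(g_c)$, $0 \leq c \leq \epsilon$, fill a non-degenerate interval $L$, and
$[t_0,t_1] \times L \subset Q$.  By Lemma~\ref{rational}, there is an arbitrarily
small $V$ such that $h_{t_1}+V$ has no rational circle.  By (P2), it has no
circle with rotation number in $J$, for some non-degenerate compact interval
$J \subset L$ with rational endpoints.  Choose $0 \leq c \leq \epsilon$ such that
$\rho(g_c) \in J$ is of bounded type.  By (P4) at $t_0$ and (P2) at $t_1$, the
family
$$
h_t(x,x')+\kappa(t)P_c(x)+(1-\kappa(t))V(x)
$$
belongs to $\OO_Q$.  It tends to $H$ as $\epsilon$ and $V$ tend to $0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
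For given $p/q$ and $n$, the set of $H$ such that $S(H)$ does not meet
$[-n,n] \times \{p/q\}$ is open by (P2) and dense by Lemma~\ref{rational}.  So
(a) holds on a residual set.  We remove from it the sets $\NN(a,b,J,n)$, for all
rational $a<b$, all windows $J$ and all $n$, as well as the boundaries of the
open sets $\OO_Q$, for all open rectangles $Q$ with rational vertices.  By
Lemma~\ref{ties}, what is left is residual.  Let $H$ belong to it.

Suppose that $h_t$ has two terminal circles.  By (a) and (P3), their rotation
numbers $\alpha_1$, $\alpha_2$ are different.  Let $J$ be the union of two small
intervals with rational endpoints around them, and take rational $a<t<b$ with
$b$ close to $t$.  Then $\tau_J(H)=t$ and $\alpha_1,\alpha_2 \in Z(H)$.  So
$H \in \NN(a,b,J,n)$ for large $n$, a contradiction.

Let $(t,\alpha)$ be terminal.  Any circle of $h_t$ with rotation number close to
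$\alpha$ is also terminal, so there is only one such circle.  If other circles
of $h_t$ came arbitrarily close to it, then by (P2) and (P3) their rotation
numbers would accumulate on $\alpha$.  So it is isolated, which proves (b).

Note next that if $H$ loses a window in $Q$, then $Q$ contains a terminal point.
Indeed, take a point $(t,\alpha)$ of $S(H) \cap ([t_0,t_1] \times J)$ with $t$
maximal.  Then $t<t_1$, and $\alpha$ is interior to $J$ by (a), so $(t,\alpha)$
is terminal.  Now let $Q$ be an open rectangle with rational vertices.  If $Q$
contains a breakup point, then $H$ loses a window in $Q$, because $S(H)$ is
closed.  If $Q$ contains a point corresponding to a $C^\infty$ circle, then $H$
lies in the closure of $\OO_Q$ by (a) and Lemma~\ref{loses}, and therefore in
$\OO_Q$.  This proves (c).
\end{proof}

\begin{rem}
By (b) and (c), in a generic family the parameters with an isolated irrational
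circle accumulate on every parameter which has a smooth KAM circle.  So they
are not confined to the neighborhood of the final breakup.
\end{rem}

\subsection{Isolated circles} \label{single}

We now answer the question of Katok and Krikorian, first in a global and then in
a perturbative form.

\begin{thm} \label{one}
There exists an exact area preserving $C^\infty$ twist map of $\R/\Z \times \R$
which has exactly one homotopically non-trivial invariant circle, and the
rotation number of this circle is irrational.
\end{thm}

\begin{proof}
Let $\beta:\R \to [0,1]$ be a $C^\infty$ function supported in $[-1,1]$ and equal
to $1$ on $[-\frac12,\frac12]$.  Let
$$
h_t(x,x')=\tfrac12 (x'-x)^2+
\Big( 1-\beta(t)\, \beta \big( \tfrac{x'-x}{R} \big) \Big) \cos 2\pi x .
$$
We have $\partial_1 \partial_2 h_t=-1+O(1/R)$, so this defines some $H \in \FF$
if $R$ is large.  Let $\tilde H$ be close to $H$ and satisfy the conclusions of
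Theorem~\ref{main}.

The translation by $\frac{\sqrt5-1}{2}$ is a circle of $h_0$, so $\tilde h_0$ has
a circle by (P4).  On the other hand,
$$
\partial_2^2 h_t(u,0)+\partial_1^2 h_t(0,v)=2-4\pi^2<0
$$
whenever $t=1$ or $|u|,|v|>R$.  By (\ref{mather}) at $x=0$, it follows that
$\tilde h_1$ has no circle, and that no $\tilde h_t$ has a circle $g$ with
$|\rho(g)| \geq R+1$.  So $S(\tilde H) \cap ([0,1] \times \R)$ is compact and
non-empty, and the largest value $\tau$ of $t$ on this set is less than $1$.  All
circles of $\tilde h_\tau$ are terminal.  By Theorem~\ref{main} there is only
one, and it is irrational.
\end{proof}

\begin{thm} \label{dense}
Let $h \in \HH$ have a $C^\infty$ circle with irrational rotation number
$\alpha$.  Then for every $\epsilon>0$, every neighborhood of $h$ contains some
$\tilde h$ which has an isolated circle with irrational rotation number in
$(\alpha-\epsilon,\alpha+\epsilon)$.
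\end{thm}

\begin{proof}
Let $Q=(-1,1) \times (\alpha-\epsilon,\alpha+\epsilon)$.  By Lemma~\ref{loses},
the constant family $h_t=h$ is approximated by families $\tilde H \in \OO_Q$,
which we may take to satisfy the conclusions of Theorem~\ref{main}.  As we saw
in its proof, $\tilde H$ then has a terminal point $(t,\alpha') \in Q$.  We take
$\tilde h=\tilde h_t$.
\end{proof}

The circles given by the KAM Theorem are $C^\infty$ \cite{SZ}, so
Theorem~\ref{dense} applies to every $h$ in a neighborhood of
$\frac12 (x'-x)^2$.  Maps with an isolated irrational circle are therefore dense
in this neighborhood.

\begin{rem}
Lemma~\ref{ties} gives no modulus of continuity for $\tau_K$, and for this
reason we need $\chi$ to be exactly constant near $C$ and near $C'$.  We do not
know whether Theorem~\ref{one} holds for real analytic maps.
\end{rem}

\end{document}
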